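# A compact complex manifold with universal singularities of holomorphic mappings

Claude

*Autonomous unpublished manuscript*

*AMS subject classification:* 32D15, 32H04, 32H50. *Key words:* meromorphic map, Hartogs extension problem, natural boundary, polynomial convexity, Hénon map.

**Abstract.** For every $n$ we construct one compact complex manifold $X_n$ such that every polynomially convex compact subset of $\mathbb C^n$ is exactly the singular set of some holomorphic mapping into $X_n$. As a consequence we answer the Hartogs extension problem for general compact targets: every open set occurs as the maximal set of parameters over which a mapping extends.

## 0. Introduction.

We study which sets can be singular for holomorphic and meromorphic mappings into a compact complex manifold, when nothing else is assumed about the target.

Write $\Vert\cdot\Vert$ for the polydisk norm and $\Delta^n$ for the unit polydisk. For a non-empty open set $U\subset\Delta^n$ and $0<r<1$ put

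$$H_U(r)=\big(\Delta^n\times\{r<|w|<1\}\big)\cup(U\times\Delta).\tag{0.1}$$

Let $f$ be a meromorphic mapping of $H_U(r)$ into a compact complex manifold $X$. The Hartogs extension problem, as posed in [Iv-3], asks for the largest open set $\hat U$ such that $f$ extends to $\hat U\times\Delta$. Under additional hypotheses on $X$ the singularities are absent or thin.

1. If $X$ is Kähler, then $\hat U=\Delta^n$ [Iv-1]. If $X$ has a $dd^c$-closed metric form, then $\Delta^n\setminus\hat U$ has $(2n-1)$-dimensional measure zero [Iv-3].
2. If $X$ has the meromorphic extension property in dimension two, then mappings of three-dimensional Hartogs figures extend outside a product of three polar sets. Singularities do occur in this case [Iv-2].
3. Compact sets with connected complement in $\mathbb C^n$, $n\ge2$, are removable if $\dim X<n$ [Ch]. They are removable up to finitely many points if $\dim X=n\le 3$ [Iv-3], [I-S].

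For arbitrary $X$ there is the Rothstein-type theorem [Iv-2, Corollary 2.5.1]: the points $z\notin\hat U$ for which $f(z,\cdot)$ extends to the disk form a pluripolar set. This says nothing about the shape of $\hat U$. Beyond it one has examples. The singular set can be an analytic set (Hopf manifolds), a ball [Ka-2], a convergent sequence or a Cantor set [Iv-3], or a fractal [K-O]. In these examples it comes from the particular construction of the target. We show that it can be prescribed, with the target fixed in advance.

**Definition.** *Let $K$ be a closed subset of a complex manifold $M$. A holomorphic mapping $f:M\setminus K\to X$ **diverges at** $K$ if it has no limit along any path in $M\setminus K$ which converges to a point of $K$.*

This excludes every kind of continuation. Let $B$ be a coordinate ball meeting $K$, and suppose that the restriction of $f$ to a component of $B\setminus K$ extends meromorphically to $B$. Follow a segment from a generic point of this component until it first meets $K$. The extension is holomorphic on the complex line through this segment, so $f$ has a limit along the segment, a contradiction.

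**Theorem.** *For every $n\ge1$ there is a compact connected complex manifold $X_n$, of dimension $22n+46$, with the following property. For every polynomially convex compact set $K\subset\mathbb C^n$ there is a holomorphic immersion $f:\mathbb{CP}^n\setminus K\to X_n$ which diverges at $K$.*

For instance, $K$ can be any convex compact set, any compact subset of $\mathbb R^n$, or a closed polydisk in a hyperplane. Our first consequence answers the question above, and involves no convexity assumption.

**Corollary 1.** *For every non-empty open $U\subset\Delta^n$ and every $0<r<1$ there is a holomorphic mapping $f:H_U(r)\to X_{n+1}$ with $\hat U=U$. Moreover, $f(z,\cdot)$ extends to the disk only for $z\in U$.*

The hypothesis of the Theorem can be localized. Call a compact subset $K$ of a Stein manifold $M$ *locally holomorphically convex* if each of its points has a compact $\mathcal O(M)$-convex neighborhood in $K$. Compact subsets of smooth totally real submanifolds have this property, and so do closures of strictly pseudoconvex domains.

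**Corollary 2.** *For every $n$ there is a compact complex manifold $Y_n$ with the following property. For every locally holomorphically convex compact set $K$ in a Stein manifold $M$ of dimension $n$, some holomorphic mapping $M\setminus K\to Y_n$ diverges at $K$.*

Spaces of rational curves are equally unconstrained. Let $\mathrm{Hol}(\mathbb{CP}^1,X)$ be the complex space of holomorphic mappings, with the topology of uniform convergence [Do].

**Corollary 3.** *Every bounded domain in $\mathbb C^n$ is biholomorphic to a closed submanifold of $\mathrm{Hol}(\mathbb{CP}^1,X_{n+1})$.*

**Remark.** By [Ch] the dimension of $X_n$ must grow at least linearly, but we do not claim that $22n+46$ is optimal. We also do not prove that *every* domain in $\mathbb C^n$ is the domain of existence of a mapping into a compact manifold. Our method does not reach Levi-indefinite boundaries.

The manifold $X_n$ compactifies the space of escaping orbits of a polynomial automorphism which is regular in the sense of Sibony [Sb]. The gluing is of the kind introduced by Kato [Ka-1] and used in [Iv-2]. It was applied to Hénon maps in [D-O], and to certain automorphisms in higher dimension in [O-R], [Re]; see also [Be, Problem 9].

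The main work is to find one automorphism whose set of bounded orbits has every $K$ as an affine slice. Some of its coordinates store an infinite program. The others compute polynomials in $z$ according to this program and expel the points $z\notin K$. The idea of storing a program in a horseshoe is due to Moore [Mo], and our coding is that of [A-A]. Prescribed shapes were approximated by polynomial Julia sets in [Li], and realized as wandering domains of transcendental automorphisms in [BT]. In both papers the map depends on the shape.

**Table of content.**

1. The compact manifold. 1.1. Escaping orbits. 1.2. Gluing.
2. A programmable automorphism. 2.1. Switches and cells. 2.2. Definition of the automorphism. 2.3. A separation lemma. 2.4. Construction of the program.
3. Proof of the Theorem and of the Corollaries.

## 1. The compact manifold.

### *1.1. Escaping orbits.*

Let $F:\mathbb C^m\to\mathbb C^m$ be a polynomial mapping of degree $4$ whose homogeneous part of degree $4$ vanishes only at the origin. For $0<\delta<1$ consider the automorphism

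$$\Phi(x,y)=(F(x)-\delta y,\;x),\qquad \Phi^{-1}(x,y)=\big(y,\;(F(y)-x)/\delta\big)$$

of $\mathbb C^{2m}$. Its orbits are the sequences $(x_j,x_{j-1})$ with

$$x_{j+1}=F(x_j)-\delta x_{j-1}.\tag{1.1.1}$$

Let $K^+$ be the set of points with bounded forward orbit, and let $U^+$ be its complement.

Take homogeneous coordinates $[x:y:h]$ on $\mathbb P=\mathbb{CP}^{2m}$, and put $I^+=\{x=0,h=0\}$ and $I^-=\{y=0,h=0\}$. Then $\Phi$ is holomorphic on $\mathbb P\setminus I^+$ and sends $\{h=0\}\setminus I^+$ into $I^-$. The same is true of $\Phi^{-1}$ with the signs exchanged.

Choose $R$ such that $\Vert F(x)\Vert\ge6\Vert x\Vert$ for $\Vert x\Vert\ge R/2$. Define a continuous function $\chi:\mathbb P\to[0,\infty]$ by

$$\chi=\max(\Vert y\Vert,R|h|)/\Vert x\Vert .$$

It equals $0$ on $I^-$ and $\infty$ on $I^+$. At an affine point with $\chi\le2$ we have $\Vert F(x)-\delta y\Vert\ge4\Vert x\Vert$. Hence, on all of $\mathbb P$,

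$$\chi\le2\quad\Longrightarrow\quad\chi\circ\Phi\le 1/2 .\tag{1.1.2}$$

An affine orbit which meets $\{\chi\le2\}$ therefore tends to infinity. An orbit which does not meet it satisfies $\Vert x_j\Vert\le\frac12\max(\Vert x_{j-1}\Vert,R)$, so it is bounded. Thus $U^+$ is the increasing union of the connected open sets $\Phi^{-j}(\mathbb C^{2m}\cap\{\chi<2\})$.

A backward orbit cannot stay in $\{\chi<2\}$, since $\Vert x\Vert$ would decrease geometrically while remaining at least $R/2$. So for $p\in U^+$ there is a least integer $j=\iota(p)$ with $\chi(\Phi^jp)<2$. Since $\chi>2$ along the orbits in $K^+$,

$$\iota(p)\to+\infty\quad\text{when $p$ converges to a point of }K^+ .\tag{1.1.3}$$

### *1.2. Gluing.*

**Proposition 1.2.1.** *There are a compact connected complex manifold $X$ of dimension $2m$ and a locally biholomorphic mapping $\pi:U^+\to X$ which diverges at $K^+$. It extends locally biholomorphically to a neighborhood of $\{h=0,\ 0<\chi<2\}$.*

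*Proof.* The closure of the graph of $\Phi$ in $\mathbb P\times\mathbb P$ is smooth outside $I^+\times I^-$. Let $\Gamma$ be a resolution of its singularities which is an isomorphism over the smooth part [Hi]. Denote the two projections by $\alpha,\beta:\Gamma\to\mathbb P$. Then $\alpha$ is biholomorphic over $\mathbb P\setminus I^+$ and $\beta$ is biholomorphic over $\mathbb P\setminus I^-$. Put

$$W=\{\chi\circ\alpha>1,\ \chi\circ\beta<2\}\subset\Gamma,\qquad V=\{1<\chi<2\}\subset\mathbb P .$$

By (1.1.2), $\alpha^{-1}(V)$ and $\beta^{-1}(V)$ are disjoint open subsets of $W$. Let $X$ be obtained from $W$ by identifying $\alpha^{-1}(v)$ with $\beta^{-1}(v)$ for $v\in V$.

The graph of this identification is $\{(w,w')\in W\times W:\alpha(w)=\beta(w')\}$, which is closed. So $X$ is a Hausdorff complex manifold. Every point of $W$ is equivalent to a point of the compact set $\{\chi\circ\alpha\ge\frac32,\ \chi\circ\beta\le\frac32\}$. So $X$ is compact.

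Let $p\in U^+$. The point $\beta^{-1}(\Phi^jp)$ lies in $W$ for $j=\iota(p)$. It also does for $j=\iota(p)+1$ if $\Phi^{\iota(p)}p\in V$, and for no other $j$. When both values occur, the two points are identified. Define $\pi(p)$ to be their class in $X$. Locally one can keep $j$ fixed, so $\pi$ is locally biholomorphic. Its image is connected and dense, so $X$ is connected.

If $h(p)=0$ and $0<\chi(p)<2$, then $\Phi^{-1}(p)\in I^+$. Hence $\beta^{-1}$ maps a neighborhood of $p$ biholomorphically into $W$, and this gives the asserted extension.

Take a continuous $\psi:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Put $\tau_0=\psi\circ\chi\circ\alpha+\psi\circ\chi\circ\beta$. For $v\in V$ we have $\tau_0(\alpha^{-1}v)=\tau_0(\beta^{-1}v)+1$. So $\tau_0$ induces a continuous mapping $\tau:X\to\mathbb R/\mathbb Z$, and the function

$$\tilde\tau(p)=\tau_0(\beta^{-1}\Phi^jp)-j$$

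is the same for all permitted $j$. It is a continuous lift of $\tau\circ\pi$ to $\mathbb R$, and $\tilde\tau\le1-\iota$.

If $\pi$ had a limit along a path converging to a point of $K^+$, then $\tilde\tau$ would have a finite limit along this path. This contradicts (1.1.3). q.e.d.

## 2. A programmable automorphism.

Fix the constants

$$\delta=10^{-3},\qquad\Lambda=2000,\qquad\eta=\varepsilon=10^{-7}.$$

We describe $F$ coordinate by coordinate, through the recurrence (1.1.1). The index $j$ is called time.

### *2.1. Switches and cells.*

A *switch* is a coordinate $a$ which obeys

$$a_{j+1}=\kappa(a_j^4-a_j)-\delta a_{j-1}.\tag{2.1.1}$$

**Lemma 2.1.1.** *For a suitable $\kappa>0$, every $\omega\in\{0,1\}^{\mathbb Z}$ determines a solution $a(\omega)$ of (2.1.1) with $|a_j(\omega)-\omega_j|\le\eta$. This correspondence commutes with shifts, and $a(0)=0$. If $k\ge1$ and $\omega,\omega'$ agree at all times at distance less than $k$ from $j$, then $|a_j(\omega)-a_j(\omega')|\le\eta^k$.*

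*Proof.* Let $\gamma_0,\gamma_1$ be the local inverses of $a\mapsto a^4-a$ with $\gamma_0(0)=0$ and $\gamma_1(0)=1$. For large $\kappa$ the operator

$$(a_j)\longmapsto\Big(\gamma_{\omega_j}\big((a_{j+1}+\delta a_{j-1})/\kappa\big)\Big)$$

maps $\{|a_j-\omega_j|\le\eta\ \text{for all }j\}$ into itself, with Lipschitz constant $\eta/2$ in the supremum norm. Let $a(\omega)$ be its fixed point. If $\omega_j=\omega_j'$, the difference of the two solutions at time $j$ is at most $\eta/2$ times the larger of the differences at times $j\pm1$. All differences are at most $2$, so the last assertion follows by induction on $k$. q.e.d.

The switch is *on* when $\omega_j=1$ and *off* otherwise. A *program* is a choice of $\omega$ for every switch. A switch which is off is not exactly zero, but it is at most $\eta^k$ at distance $k$ from the times when it is on.

A *cell* is a coordinate $v$ which obeys

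$$v_{j+1}=\mu_jv_j-\delta v_{j-1}+\Lambda v_j^4+e_j,\qquad\mu_j=1+\delta-\tfrac12b_j+\Lambda c_j .\tag{2.1.2}$$

Here $b$ and $c$ are switches, possibly with $c$ absent, and $e$ is called the *input*. The *mode* of the cell is *damped* if $b$ is on, *amplified* if $c$ is on, and *idle* if both are off. They will never be on together.

We have $(\Lambda+1)\eta\le\delta$, so $|\mu_j|\ge\frac12$. By the contraction principle the equation

$$q_j=\mu_j-\delta/q_{j-1},\qquad j\in\mathbb Z,$$

has a unique solution with $|q_j-\mu_j|\le0.0025$. It satisfies

$$0.49\le|q_j|\le0.51\ \ \text{(damped)},\qquad|q_j-1|\le0.01\ \ \text{(idle)},\qquad\Lambda\le|q_j|\le\Lambda+2\ \ \text{(amplified)}.$$

**Lemma 2.1.2.** *If $k\ge1$ and, for two programs, the modes of a cell agree at all times at distance less than $k$ from $j$, then $|q_j-q_j'|\le100^{-k}$.*

*Proof.* We have $|\mu_j-\mu'_j|\le\delta\eta^{k-1}$. For $k=1$ this gives $|q_j-q'_j|\le\delta+0.005$. For $k\ge2$ use $|q_j-q'_j|\le\delta\eta^{k-1}+0.005\,|q_{j-1}-q'_{j-1}|$ and induction. q.e.d.

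For a cell which is always idle, $q_j\equiv1$. For one which is always amplified, $q_j$ is a constant, which we denote by $\lambda$. Comparison with these two programs gives

$$\prod|q_j|\in[0.95,1.05]\ \text{ on an idle interval},\qquad\prod|q_j/\lambda|\in[0.95,1.05]\ \text{ on an amplified interval}.\tag{2.1.3}$$

A *gain* of the cell is a non-zero solution of $\ell_{j+1}=q_j\ell_j$. The next lemma says that a small cell with small input follows its gain.

**Lemma 2.1.3.** *Put $Y_j=v_j/\ell_j$. Suppose that $|Y_{j_0}|\le A$ and*

$$E:=|Y_{j_0}-Y_{j_0-1}|+\sum_{j_0\le j<j_1}\Big(\frac{|e_j|}{|\ell_{j+1}|}+16\Lambda A^4\frac{|\ell_j|^3}{|q_j|}\Big)\le\frac A2 .$$

*Then $\sum_{j_0<j\le j_1}|Y_j-Y_{j-1}|\le2E$. In particular $|Y_j-Y_{j_0}|\le2E$ for $j_0\le j\le j_1$.*

*Proof.* Since $\mu_j\ell_j=\ell_{j+1}+\delta\ell_{j-1}$, equation (2.1.2) becomes

$$Y_{j+1}-Y_j=\frac{\delta}{q_jq_{j-1}}(Y_j-Y_{j-1})+\frac{e_j}{\ell_{j+1}}+\Lambda\frac{\ell_j^3}{q_j}Y_j^4 .$$

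The first coefficient has modulus less than $\frac12$. As long as $|Y_j|\le2A$, summation bounds the total variation of $Y$ by $2E\le A$. So the bound $|Y_j|\le2A$ persists. q.e.d.

### *2.2. Definition of the automorphism.*

We use the following cells:

- *data cells* $d^0,\dots,d^n$, with a common damping switch;
- two *registers* $s,s'$, each with its own damping switch;
- two *banks* of *test cells*, each consisting of cells $u^\nu,\tilde u^\nu$, $\nu=0,\dots,n$.

All test cells share one damping switch. Each bank has its own amplifying switch, and no other cell has one. The banks are numbered modulo $2$.

Let $a^*$ be the solution of (2.1.1) which is on at exactly one time. Put $\sigma=(1-\delta)^{-1}\sum_ja_j^*$, so that $|\sigma-1|<0.01$. The input of a cell is $\sigma^{-1}\sum a\cdot(\text{source})$. The sum runs over the sources in the following table, and every term has its own *input switch* $a$.

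| cell | sources |
|---|---|
| $d^\nu$ | none |
| $s$ | $d^0,\ -d^0,\ id^0,\ -id^0,\ s'$ |
| $s'$ | $d^0s,\ \dots,\ d^ns$ |
| each test cell | $s$ |

Note that the test cells influence no other coordinate. Finally add *guards* $g^1,\dots,g^n$, which obey $g_{j+1}=g_j^4-\delta g_{j-1}$.

There are $5n+7$ cells, $5n+16$ switches and $n$ guards, so $m=11n+23$. These recurrences have the form (1.1.1). The part of degree $4$ of each component of $F$ is a non-zero multiple of the fourth power of the corresponding coordinate. So §1 applies.

Given a program and $z\in\mathbb C^n$, we start the orbit as follows. The switches take the values given by Lemma 2.1.1. At both times $-1$ and $0$ we put

$$d^\nu=\varepsilon z_\nu\quad(\text{with }z_0:=1),\qquad g^\nu=\tfrac32z_\nu ,$$

and we set all other cells to zero. The starting point $(x_0,x_{-1})$ thus has the form

$$\phi(z)=(Sz+p,\;Sz+p'),\tag{2.2.1}$$

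where $S:\mathbb C^n\to\mathbb C^m$ is a fixed linear injection and $p,p'$ depend only on the program.

**Proposition 2.2.1.** *For every polynomially convex compact set $K\subset\{\Vert z\Vert\le\frac12\}$ there is a program with $\phi^{-1}(K^+)=K$.*

The proof occupies the rest of §2.

### *2.3. A separation lemma.*

A bank has room for only $n+1$ polynomials. This is enough by the following statement, which is close to Bishop's theorem on special analytic polyhedra [Bi].

**Lemma 2.3.1.** *Let $L,C\subset\mathbb C^n$ be disjoint compact sets, with $L$ polynomially convex, and let $\Theta>0$. There is a polynomial mapping $P:\mathbb C^n\to\mathbb C^{n+1}$ with $\Vert P\Vert<1$ on $L$ and $\Vert P\Vert>\Theta$ on $C$.*

*Proof.* By compactness there is a polynomial mapping $G=(G_1,\dots,G_l)$ with $\Vert G\Vert\le\frac12$ on $L$ and $\Vert G\Vert\ge1$ on $C$. Put $G^{[k]}=(G_1^k,\dots,G_l^k)$ and $\varrho=k^{-n-1}$.

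The unit vector $w_k=G^{[k]}/\Vert G\Vert^k$ is an $O(k)$-Lipschitz function on $C$. So there is a set $Z\subset C$ of $O((k/\varrho)^{2n})$ points such that every value of $w_k$ on $C$ is within $\varrho/2l$ of a value on $Z$.

Let $M$ be an $(n+1)\times l$ matrix with independent entries, uniformly distributed in the unit disk. For a fixed unit vector $w$, the probability that $\Vert Mw\Vert\le\varrho$ is at most $\varrho^{2n+2}$. The probability that this happens for some $w\in w_k(Z)$ is therefore $O(k^{2n}\varrho^2)=O(k^{-2})$.

For large $k$ we thus find $M$ with $\Vert MG^{[k]}\Vert\ge\varrho/2$ on $C$, while $\Vert MG^{[k]}\Vert\le l2^{-k}$ on $L$. A multiple of $MG^{[k]}$ is as required. q.e.d.

### *2.4. Construction of the program.*

Put $L_{-1}=L_0=\bar\Delta^n$. For $k\ge1$ choose polynomially convex compact neighborhoods $L_k\subset\operatorname{int}L_{k-1}$ of $K$, with $\bigcap L_k=K$. Put $C_k=L_{k-2}\setminus\operatorname{int}L_{k-1}$. Then

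$$C_k\cap L_k=\emptyset,\qquad\bigcup_{k\ge1}C_k=\bar\Delta^n\setminus K .\tag{2.4.1}$$

The $k$-th stage of the program will use bank $k$ to expel $C_k$, while keeping this bank small on $L_k$. We lose control of the bank on $L_{k-1}\setminus L_k$. That set is expelled at the next two stages, the first of which uses the other bank.

All switches are off at negative times. Stage $k$ occupies the times $J_k\le j<J_{k+1}$, with $J_1=0$. It has an integer parameter $t=t_k$. We require $t_0\le t_1\le t_2\le\cdots$, where $t_0$ is a large constant depending only on $n$. A stage has three phases, and switches not mentioned are off.

**A. Clearing.** This lasts $2t^2$ steps. The data cells are damped during the first $t$ steps, and all other cells during the first $t^2$ steps.

**B. Arithmetic.** This is a finite list of *blocks*. A block consists of $t^2$ steps with all switches off, then one event, then $t^2$ more steps with all switches off. The event is either a *pulse*, in which one input switch is on for one step, or an *erasure*, in which one register is damped for $t^2$ steps.

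**C. Test.** All switches are off for $t^2$ steps. Then bank $k$ is amplified for $T$ steps.

The values of a switch depend slightly on the future of the program. For this reason all assertions and estimates below are meant *uniformly over all ways of completing the program by further stages of this shape*.

We choose the stages inductively so that the following holds for $z\in\bar\Delta^n$.

$(\mathrm I_k)$

(i) Up to time $J_k$ the data cells and the registers have modulus at most $1$. So do the test cells if $z\in K$.

(ii) At times $J_k-1$ and $J_k$ the registers have modulus at most $\varepsilon$. So do the cells of bank $k$ if $z\in L_{k-2}$, and the cells of bank $k+1$ if $z\in L_{k-1}$.

(iii) The gain of the data cells, normalized by $\ell_0=\varepsilon$, satisfies $\sum_{0\le j<J_k}|\ell_j|^3+3|\ell_{J_k}|^3\le3\varepsilon^3$.

Clearly $(\mathrm I_1)$ holds. Assume $(\mathrm I_k)$. We shall choose stage $k$ so that $(\mathrm I_{k+1})$ holds, together with the following.

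$(\mathrm T_k)$ For every $z\in C_k$, some test cell satisfies $|v_j|\ge2$ and $|v_{j-1}|\le|v_j|$ at some time $j$.

Write $J=J_k$ and $J'=J_{k+1}$. The list of blocks will be chosen in Step 4, independently of $t$, and $T=O(t)$ will be chosen in Step 5. So the stage has length $O(t^2)$. The symbols $o$ and $O$ refer to $t\to\infty$, with the earlier stages and the list fixed. They are uniform in $z$, where for a test cell $z$ is restricted as in (ii). A quantity is *negligible* if it is $O(e^{-ct^2})$ for some $c>0$.

*Step 1. The data cells.*

Their gain satisfies $|\ell_{J+l}|\le0.51^l|\ell_J|$ for $l\le t$. During the rest of the stage it is at most $1.05\cdot0.51^t|\ell_J|$ in modulus. For large $t$ this gives $\sum_{J\le j<J'}|\ell_j|^3\le2|\ell_J|^3$ and $3|\ell_{J'}|^3\le|\ell_J|^3$. This proves (iii) for $k+1$.

We have $d^\nu_j=\ell_j\,\xi_j(z_\nu)$, where $\xi_j$ is a polynomial in one variable, $\xi_0(w)=w$ and $\xi_{-1}(w)=q_{-1}w$. Lemma 2.1.3 with $A=3$ gives

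$$|\xi_j(w)-w|\le0.1\qquad(|w|\le3,\ 0\le j\le J').\tag{2.4.2}$$

In particular the data cells stay bounded by $1$.

Consider the auxiliary program in which the data cells are damped forever from time $J$ on. By the same lemma its polynomials $\xi_j^*$ converge uniformly on $|w|\le3$ to a function $\xi$, which also satisfies (2.4.2). We claim that

$$\xi_j=\xi+o(1)\qquad\text{for }J+t\le j\le J'.$$

Fix $j_0>J$. By Lemmas 2.1.1 and 2.1.2, $\xi_{j_0}\to\xi^*_{j_0}$ and $\xi_{j_0-1}\to\xi^*_{j_0-1}$ as $t\to\infty$. For large $j_0$, Lemma 2.1.3 started at $j_0$ with $A=4$ gives

$$|\xi_j-\xi_{j_0}|\le2|\xi^*_{j_0}-\xi^*_{j_0-1}|+\mathrm{const}\cdot0.51^{3(j_0-J)}+o(1)\qquad(j_0\le j\le J').$$

Letting $j_0\to\infty$ proves the claim.

Let $\rho$ be the value of $\ell_{J+2t^2}$ for the auxiliary program in which the data cells are idle forever from time $J+t$ on. Then $\log(1/|\rho|)$ is comparable to $t$. Neither $\xi$ nor $\rho$ depends on the list of blocks, on $T$, or on later stages. By Lemma 2.1.2, $\ell_j=\rho(1+o(1))$ during phase B. Hence during that phase

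$$d_j^\nu=\rho\,(\zeta_\nu+o(1)),\qquad\zeta_\nu:=\xi(z_\nu).\tag{2.4.3}$$

*Step 2. Clearing.*

Let $v$ be a register or a test cell. Normalize its gain by $\ell_J=1$, and apply Lemma 2.1.3 on phase A with $A=10\Lambda\varepsilon=0.002$.

By (ii), $|Y_J-Y_{J-1}|\le(\Lambda+3)\varepsilon$. For large $t$ the sum of $|\ell_j|^3$ over the phase is at most $2$, so the terms containing $A^4$ contribute less than $A/10$ to $E$.

At time $J+l$, with $0\le l<2t^2$, each input switch has modulus at most $\eta^{t_0^2+l}+\eta^{3t^2-l}$. Also $|\ell_{J+l+1}|\ge0.95\cdot0.49^{\min(l+1,t^2)}$. As long as the registers are bounded by $1$, the inputs therefore contribute at most

$$\mathrm{const}(n)\cdot\big(\eta^{t_0^2}+(3\eta)^{t^2}\big).$$

We fix $t_0$ so that this is at most $\varepsilon$ for all $t\ge t_0$.

Thus $E\le A/2$ and $|v_j|\le2A|\ell_j|$. By induction on $j$ the registers do remain bounded by $1$. At the last two times of phase A, all registers and test cells are negligible.

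*Step 3. The effect of a block.*

Let $Q$ be a homogeneous polynomial of degree $N\ge1$ in $\zeta=(\zeta_0,\dots,\zeta_n)$. Say that a cell *holds* $Q$ at time $j$ if both $v_{j-1}$ and $v_j$ equal $\rho^N(Q(\zeta)+o(1))$. Call it *empty* if it holds the zero polynomial in every degree. A negligible cell is empty.

Suppose that every register and test cell holds some polynomial at the start of a block. We claim:

(a) A cell which is neither erased nor the target of the pulse holds the same polynomial throughout the block.

(b) An erased register is empty at the end of the block.

(c) Suppose that the target of the pulse holds $Q$ and that its source equals $\rho^N(Q'(\zeta)+o(1))$, where $Q,Q'$ have the same degree $N$. Then at the end the target holds $Q+Q'$.

During the block all switches except the active one are at most $\eta^{t^2}$. Normalize the gains to be $1$ at the start. They then lie between $0.9\cdot0.49^{t^2}$ and $1.2$ in modulus. As long as the registers are bounded by $1$, the inputs through inactive switches make a negligible contribution to $E$. This bound on the registers follows from the estimates below by induction on time.

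For a cell holding a polynomial of degree $N$, apply Lemma 2.1.3 with $A$ a large constant times $|\rho|^N$. In cases (a) and (b) we get

$$E=o(\rho^N)+O(t^2\rho^{4N})=o(\rho^N).$$

In case (a) the gain is $1+o(1)$ by Lemma 2.1.2. In case (b) the final gain is negligible. This proves (a) and (b).

In case (c) the cells which make up the source are covered by (a) and (2.4.3). Lemma 2.1.3 shows that $v=O(\rho^N)$ throughout the block. With $a^*$ centered at the pulse, (2.1.2) then reads

$$v_{j+1}-v_j=\delta(v_j-v_{j-1})+\sigma^{-1}a_j^*\,\rho^N\big(Q'(\zeta)+o(1)\big)+O(\rho^{4N}).$$

So the increments are $o(\rho^N)$ at both ends of the block. Summing over the block and using the definition of $\sigma$, we obtain (c).

*Step 4. The list of blocks.*

Start with empty registers. One pulse puts any of $\pm\zeta_0,\pm i\zeta_0$ into $s$. To multiply the content of $s$ by $\zeta_\nu$, use four blocks: send $d^\nu s$ to $s'$, erase $s$, send $s'$ to $s$, erase $s'$. Two more blocks add the content of $s$ to a chosen test cell and erase $s$.

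By repetition we can load the cells of bank $k$ with any homogeneous polynomials of a common degree which are divisible by $\zeta_0$ and have coefficients in $\mathbb Z[i]$. The registers and the other bank are left empty.

Put $\Theta=\Lambda^2/\varepsilon$, and take $P$ from Lemma 2.3.1 for the sets $L_k$ and $C_k$. By (2.4.2) and Rouché's theorem, $\xi$ has a holomorphic inverse on the disk of radius $2$. So $P$ is a holomorphic function of $(\zeta_1,\dots,\zeta_n)$ on the polydisk of radius $2$, in which $\bar\Delta^n$ corresponds to a compact subset.

Approximate this function by a Taylor polynomial and homogenize it by means of the non-zero constant $\zeta_0=\xi(1)$. Then approximate the coefficients in $\mathbb Q[i]$ and clear denominators. We obtain polynomials $Q=(Q_0,\dots,Q_n)$ of the kind just described, of a common degree $N$, and a number $B>0$, such that

$$\Vert Q(\zeta)\Vert<B\quad\text{for }z\in L_k,\qquad\Vert Q(\zeta)\Vert>\Theta B\quad\text{for }z\in C_k .\tag{2.4.4}$$

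Choose the list of blocks which loads $Q_\nu$ into $u^\nu$ and $40Q_\nu$ into $\tilde u^\nu$, in bank $k$.

*Step 5. The test.*

Let $T$ be the largest integer with

$$|\lambda|^T|\rho|^NB\le\varepsilon/100 .\tag{2.4.5}$$

Then $T\to\infty$ and $T=O(t)$. Let $j_0$ be the first time of phase C. All input switches are negligible during this phase. The registers and the other bank are idle, so by (2.1.3) and Lemma 2.1.3 they remain $O(\rho)$.

The cells of bank $k$ have a common gain, which we normalize by $\ell_{j_0}=1$. By (2.1.3),

$$0.9\le|\ell_{j_0+t^2+l}|/|\lambda|^l\le1.11\qquad(0\le l\le T).\tag{2.4.6}$$

Let $v$ be one of these cells. Let $A\ge|v_{j_0}|$ be such that $A/|\rho|^N$ lies between two positive constants. Suppose that $j_0<j_1\le J'$ and $A|\ell_{j_1-1}|\le\frac1{10}$. In Lemma 2.1.3 the initial term, the inputs and the idle steps contribute $o(A)$ to $E$. On the amplified steps $|q_j|\ge\Lambda$, so these contribute at most $17A^4|\ell_{j_1-1}|^3$. For large $t$ we get $E\le A/50$, and therefore

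$$|v_j-\ell_jv_{j_0}|\le A|\ell_j|/25\qquad(j_0\le j\le j_1).\tag{2.4.7}$$

Let $z\in L_k$, and take $A=41B|\rho|^N$. By (2.4.5) and (2.4.6), $A|\ell_j|\le\varepsilon/2$ up to time $J'$. So (2.4.7) gives $|v_j|\le\varepsilon$ throughout phase C. Together with the previous steps, this proves $(\mathrm I_{k+1})$.

Let $z\in C_k$, and choose $\nu$ with $|Q_\nu(\zeta)|>\Theta B$. Put $A=|u^\nu_{j_0}|$ and $\tilde A=|\tilde u^\nu_{j_0}|$. For large $t$,

$$39\le\tilde A/A\le41,\qquad\tilde A\ge39\,\Theta B|\rho|^N .$$

The maximality of $T$ and (2.4.6) give

$$\tilde A|\ell_{J'-1}|\ge\frac{39\cdot0.9\,\Theta\varepsilon}{100|\lambda|^2}>\frac1{10}.$$

Let $j_1\le J'-1$ be the first time in phase C with $\tilde A|\ell_{j_1}|>\frac1{10}$. For large $t$ it lies in the amplified interval. There are two cases.

*Case 1:* $\tilde A|\ell_{j_1}|\ge3$. Then (2.4.7), applied to $\tilde u^\nu$, gives $|\tilde u^\nu_{j_1}|\ge2$ and $|\tilde u^\nu_{j_1-1}|\le1$.

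*Case 2:* $\tilde A|\ell_{j_1}|<3$. Then $A|\ell_{j_1}|\le\frac3{39}<\frac1{10}$ and $A|\ell_{j_1+1}|\ge\Lambda/410>3$. Now (2.4.7), applied to $u^\nu$ with $j_1+1$ in place of $j_1$, gives $|u^\nu_{j_1+1}|\ge2$ and $|u^\nu_{j_1}|\le1$.

This proves $(\mathrm T_k)$. The second cell of each pair is needed because a single cell can land at modulus about $1$ and remain bounded. We now fix $t_k\ge t_{k-1}$ so large that all the estimates above hold. The induction is complete.

*Step 6. End of the proof of Proposition 2.2.1.*

Consider the infinite program just constructed. The switches are always bounded.

If $z\in K$, the cells are bounded by $(\mathrm I_k)$(i). The guards start with modulus at most $\frac34$ and keep this bound. So $\phi(z)\in K^+$.

If $\Vert z\Vert>1$, some guard starts with modulus greater than $\frac32$. Its modulus is at least tripled at every step, so $\phi(z)\notin K^+$.

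If $z\in\bar\Delta^n\setminus K$, then $z\in C_k$ for some $k$, by (2.4.1). Take the cell and the time given by $(\mathrm T_k)$. The input of this cell is at most $2$ at all times, because $|s|\le1$. Whenever $|v_j|\ge2$ and $|v_{j-1}|\le|v_j|$, equation (2.1.2) gives

$$|v_{j+1}|\ge\big(8\Lambda-(\Lambda+2)-\delta-1\big)|v_j|\ge2|v_j|,$$

whatever the mode. So this cell tends to infinity, and $\phi(z)\notin K^+$. q.e.d.

## 3. Proof of the Theorem and of the Corollaries.

*Proof of the Theorem.* Let $X_n$ and $\pi$ be given by Proposition 1.2.1 for the automorphism of 2.2. Then $\dim X_n=2m=22n+46$.

After a homothety we may assume that $K\subset\{\Vert z\Vert\le\frac12\}$. Take $\phi$ from Proposition 2.2.1. By (2.2.1) it extends to a linear embedding $\mathbb{CP}^n\to\mathbb P$, which sends the hyperplane at infinity into $\{h=0,\ \chi=1\}$. Hence $f=\pi\circ\phi$ is a holomorphic immersion of $\mathbb{CP}^n\setminus K$. It diverges at $K$ because $\pi$ diverges at $K^+$. q.e.d.

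For Corollaries 1 and 3 we use the following observation. Let $Z\subset\mathbb C^n$ be any non-empty compact set. Take a Cantor set $\mathcal C\subset\mathbb R$ and a continuous surjection $\psi:\mathcal C\to Z$, and put

$$K_Z=\{(\psi(c),c):c\in\mathcal C\}\subset\mathbb C^{n+1}.$$

By the Weierstrass theorem, polynomials in the last coordinate are dense in the continuous functions on $K_Z$. So $K_Z$ is polynomially convex. Let $f:\mathbb{CP}^{n+1}\setminus K_Z\to X_{n+1}$ be given by the Theorem.

For $z\notin Z$ the mapping $f_z=f(z,\cdot)$ is holomorphic on all of $\mathbb{CP}^1$. For $z\in Z$ it is holomorphic outside the non-empty compact set $\psi^{-1}(z)\subset\mathcal C$, and it diverges at this set.

*Proof of Corollary 1.* Take $Z=\bar\Delta^n\setminus U$ and $\mathcal C\subset[0,r/2]$. Then $f$ is holomorphic on $H_U(r)$.

Let $z\in Z$, and suppose that $f_z$ extends from the annulus to the disk. Since $\Delta\setminus\mathcal C$ is connected, the extension coincides with $f_z$ outside $\psi^{-1}(z)$. This contradicts divergence. A meromorphic extension of $f$ over a neighborhood of $z$ would restrict to such an extension of $f_z$. So $\hat U=U$. q.e.d.

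*Proof of Corollary 2.* Embed $M$ properly in $\mathbb C^N$, $N=2n+1$. Compact $\mathcal O(M)$-convex sets become polynomially convex. Take a grid of closed cubes $Q$ so fine that each $K\cap Q$ lies in a polynomially convex subset of $K$. Then each $K\cap Q$ is itself polynomially convex.

Sort the cubes into $4^N$ classes according to the parities of their positions. Within a large box, the cubes of one class form a product $\Pi$ of planar sets, each a finite union of disjoint closed squares. So $\Pi$ is polynomially convex. By the Oka–Weil theorem, the characteristic function of each cube is a uniform limit of polynomials on $\Pi$. It follows that the hull of $K\cap\Pi$ meets each cube $Q$ in the hull of $K\cap Q$. Thus $K\cap\Pi$ is polynomially convex.

So $K$ is a union of $4^N$ polynomially convex compact sets. Apply the Theorem to each of them. Together the resulting mappings define a holomorphic mapping of $M\setminus K$ into $Y_n=(X_N)^{4^N}$. At every point of $K$ at least one of its components diverges. q.e.d.

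*Proof of Corollary 3.* Let $D$ be a bounded domain, and take $Z=\partial D$. The mapping $z\mapsto f_z$ from $D$ to $\mathrm{Hol}(\mathbb{CP}^1,X_{n+1})$ is holomorphic.

All the vertical lines pass through one point $o$ at infinity. In suitable affine coordinates centered at $o$, the derivative of $f_z$ with respect to $1/w$ at $w=\infty$ is $df_o(z,1)$. Since $df_o$ is injective, $z\mapsto f_z$ is an injective immersion.

It is also proper. Otherwise there would be points $z_l\to z\in\partial D$ for which $f_{z_l}$ converges uniformly on $\mathbb{CP}^1$. The limit would be a continuous extension of $f_z$ across $\psi^{-1}(z)$, which is impossible. q.e.d.
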